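\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fC}{\mathfrak C}
\newcommand{\fW}{\mathfrak W}
\newcommand{\sL}{\mathsf L}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cru}{\lessapprox}
\newcommand{\shp}{\preceq}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
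\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[Stability for multi-localized data]{Stability of Minkowski spacetime for multi-localized initial data of infinite mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Minkowski spacetime is globally stable under vacuum perturbations made of finitely or infinitely many small localized sources. The only requirement on their positions is that a ball of radius $R$ contain $O(R^\delta)$ of them, for a small $\delta>0$. This hypothesis is translation invariant, the admissible size of a source depends neither on the number of sources nor on the distances between them, and the total mass may be infinite. The development is causally geodesically complete, the metric decays at almost the linear rate, and the sources decouple as they are moved apart. This settles the evolution problem for the small multi-localized data of Anderson, Corvino and Pasqualotto. The proof uses a generalized wave gauge in which the Einstein equations satisfy a null condition without reference to any center.
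\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we study the evolution under the Einstein vacuum equations of many localized sources of gravitational radiation. We show that Minkowski spacetime is asymptotically stable relative to such data, under a hypothesis which singles out no origin.

The model examples are the time-symmetric data of Anderson--Corvino--Pasqualotto \cite{ACP}. These are scalar-flat metrics on $\R^3$ which are close to the Euclidean metric $\mathring g$ in the balls $B(p_n,2)$, and which agree outside these balls with the Brill--Lindquist metric
\begin{equation}\label{eq:BL}
\Big(1+\sum_n\frac{m_n}{2|x-p_n|}\Big)^4\mathring g .
\end{equation}
They were constructed with two dynamical questions in mind, both left open in \cite{ACP}: whether the developments disperse, and whether the sources decouple as their separation grows. We answer both questions affirmatively. Our results cover the following classes of data.
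\begin{enumerate}
\item Any finite number of small, well separated sources, in any geometric arrangement. The smallness is independent of their number, so the ADM mass can be arbitrarily large.
\item Infinitely many sources of the same strength, placed on a sparse set. Here $\sum m_n=\infty$, and the curvature does not tend to zero at spatial infinity.
\item Sparse superpositions of outgoing waves which are already far from their centers. No smallness of the energies of these waves is assumed.
\end{enumerate}
Neither time symmetry nor the form \eqref{eq:BL} is needed.

\subsection{Statements}

A \emph{configuration} is a finite or countable family of points $p_n\in\R^3$ with amplitudes $a_n>0$. We call it \emph{$\delta$-sparse above the scale $R_0$} if
\begin{equation}\label{eq:sparse}
\sum_{|p_n-x|\le R}a_n\le R^\delta\qquad\text{for all }x\in\R^3,\ R\ge R_0 .
\end{equation}
We put $\jb x=(1+|x|^2)^{1/2}$ and $A_j(x)=\sum_na_n\jb{x-p_n}^{-j}$. We write $\mathbf m$ for the Minkowski metric and $\nabla$ for the Euclidean spatial gradient.

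\begin{thm}\label{thm:main}
For every $\kappa>0$ there are $\delta,\varepsilon_0,C>0$ and $N_0\in\mathbb Z_+$ such that the following holds. Consider a configuration which is $\delta$-sparse above the scale $1$. Let $(\R^3,\bar g,K)$ be a smooth solution of the vacuum constraint equations such that, for some $\varepsilon\le\varepsilon_0$ and all $2\le j\le N_0$,
\begin{equation}\label{eq:data}
|\bar g-\mathring g|\le\varepsilon A_1,\qquad|\nabla\bar g|+|K|\le\varepsilon A_2,\qquad|\nabla^j\bar g|+|\nabla^{j-1}K|\le\varepsilon A_3 .
\end{equation}
Then the maximal globally hyperbolic development is causally geodesically complete. Its future half is covered by coordinates $(t,x)\in[0,\infty)\times\R^3$ in which
\[
|\partial^j(g-\mathbf m)|\le C\varepsilon(1+t)^{-1+\kappa},\qquad j=0,1,2 .
\]
\end{thm}

For the data of \cite{ACP} this gives the following.

\begin{cor}\label{cor:ACP}
For every $C_*\ge1$ there is $\varepsilon>0$ with the following property. Suppose that every ball of radius $R\ge1$ contains at most $C_*R^\delta$ of the points $p_n$, and that $0<m_n\le\varepsilon$. Let $\bar g$ be a smooth scalar-flat metric on $\R^3$ which equals \eqref{eq:BL} outside the balls $B(p_n,2)$ and is $\varepsilon$-close to $\mathring g$ in $C^{N_0}$ on each of them. Then the development of $(\bar g,0)$ is causally geodesically complete and decays as in Theorem~\ref{thm:main}.
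\end{cor}

We comment on the scope of these statements.
\begin{itemize}
\item The centers constructed in \cite[Section 3]{ACP} satisfy $|p_n|\ge2|p_{n-1}|$ and $|p_n-p_j|\ge\max(5,|p_n|/2)$ for $j<n$. A ball of radius $R$ contains $O(1+\log R)$ of them, also after any dilation by a factor at least $1$. Hence the corollary applies to the data of \cite[Theorem 1.3]{ACP}, uniformly in the dilation. All the masses may be equal.
\item For $n_0$ points at mutual distances greater than $2n_0^{1/\delta}$ we can take $C_*=1$. This covers \cite[Corollary 1.4]{ACP}, with $\varepsilon$ independent of $n_0$ and of the ratios of the distances.
\item We make no attempt to optimize $\delta$ or $N_0$, and we do not determine the largest admissible $\delta$.
\end{itemize}

Theorem~\ref{thm:main} follows from a result in which dispersion takes the place of smallness. Let $f_\la=P_\la f$, $\la\in2^{\mathbb Z}$, be the Littlewood--Paley pieces of $f$, let $|D|=\sqrt{-\Delta}$, and let $\|\cdot\|$ be the norm of $L^2(\R^3)$. Set
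\[
\|f\|_\la=\|\jb{\la x}f_\la\|,\qquad\|f\|_{X^j}=\sup_\la\la^{\delta-1/2}\jb\la^j\|f\|_\la .
\]

\begin{thm}\label{thm:out}
For every $\kappa>0$ there are $\delta,T_1,C>0$ and $N\in\mathbb Z_+$ such that the following holds for all $T_0\ge T_1$. Consider a configuration which is $\delta$-sparse above the scale $T_0$. Let $(\mathbf m+h,\pi)$ be Cauchy data for $(g,\partial_tg)$ on $\{t=T_0\}$ which satisfy the constraints and the wave coordinate condition. Assume that $h=\sum_\la h_\la$ and
\[
\pi+i|D|h=\sum_n(e^{iT_0|D|}f_n)(\cdot-p_n),\qquad\|f_n\|_{X^{N+1}}\le a_n .
\]
Then the induced geometric data have a future causally geodesically complete development $([T_0,\infty)\times\R^3,g)$, with $|\partial^j(g-\mathbf m)|\le Ct^{-1+\kappa}$ for $j\le2$.

Moreover, in the gauge of Section~\ref{sec:gauge}, the decomposition persists in the form $\pi+i|D|h=\sum_nU_n(t)$, with $\|e^{-it|D|}U_n(t,\cdot+p_n)\|_{X^{10}}\le a_nt^\kappa$. There are functions $S_n\in L^1(\R^3_\xi)$ such that
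\begin{equation}\label{eq:spectrum}
\big\|\widehat U_n(t)\otimes\overline{\widehat U_n(t)}-S_n\big\|_{L^1}\le Ca_n^2t^{-\delta}.
\end{equation}
\end{thm}

We call $S_n$ the \emph{spectrum} of the $n$th source. It records, in our gauge, the wave energy radiated by that source at each frequency, direction and polarization. The proof of Theorem~\ref{thm:main} assigns functions $f_n$, and hence spectra, to any data satisfying \eqref{eq:data}.

\begin{cor}[Decoupling]\label{cor:dec}
Consider a sequence of data sets as in Theorem~\ref{thm:main}, with $p_1=0$, with $a_1$ fixed, and with $\inf_{n\ne1}|p_n|\to\infty$. Suppose that the data converge in $C^\infty_\loc$. Then the limit satisfies \eqref{eq:data} with the single center $p_1$, and $S_1$ converges in $L^1$ to the spectrum of this isolated source.
\end{cor}

\subsection{Motivation and earlier work}

The stability of Minkowski spacetime was proved by Christodoulou--Klainerman \cite{CK}, and later in wave coordinates by Lindblad--Rodnianski \cite{LR10}; see also \cite{HV,IP}. The required spatial decay has since been lowered by Bieri \cite{Bieri}, Shen \cite{Shen23,Shen26}, Luk--Oh--Warnick \cite{LOW} and LeFloch--Ma \cite{LM}. The most recent of these results allow arbitrarily slow or borderline decay, and do not require finite mass. All of them measure the data with weights centered at one point, and need at least that $\jb x^2$ times the curvature be small in an averaged sense. This fails for two fixed sources once they are far enough apart. Conversely, our theorem does not treat slowly decaying tails. Luk--Oh \cite{LO} proved the stability of large dispersive solutions, again in a centered norm and with a global solution given in advance.

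The closest result to ours is due to Anderson--Pasqualotto \cite{AP}. They proved global stability for quasilinear wave equations satisfying the classical null condition, for data localized near finitely many points, with smallness independent of the scale of the configuration. The Einstein equations in wave coordinates satisfy only the weak null condition \cite{LR03}. In addition, the mass of each source bends the light cones of all the others, and in our setting this mass is large. The extension of \cite{AP} to the Einstein equations is posed in \cite[Section 1.2]{ACP}, as a step toward stability in translation-invariant spaces.

We use several established techniques. Gauge source functions go back to Friedrich \cite{Fr}, and sources adapted to a single family of outgoing cones appear in \cite{Hun,HV,Hin}. Our nonlocal null forms resemble those of the Coulomb gauge \cite{KM}. We use normal forms \cite{Sha}, and the relation between null forms and space-time resonances \cite{PS}. The observation that long-range effects change the phase of the Fourier transform, but not its modulus, is the basis of modified scattering \cite{HN,DP,IP}.

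\subsection{Description of the proof}

The weak null condition is normally exploited in a null frame adapted to one center, and we have no such frame. We therefore first choose a translation-invariant quadratic gauge source which cancels the weak null term. The equation for $W=\pi+i|D|h$ is then written as a linear equation whose coefficients depend on $W$. Solving this linear equation separately for each source gives $W=\sum U_n$.

For each $n$ we propagate a single weight $x-p_n$ on the profile $e^{-it|D|}U_n$. The bootstrap assumption is that this norm grows at most like $t^\eta$. It gives decay at the rate $t^{-1+C\eta}$, and we call such bounds \emph{crude}. They cannot close the argument. A wave of large mass, focused into an angle $t^{-\eta}$, would deflect the other waves by at least as much as the assumption allows.

The main step is to rule out this focusing. The crude bounds suffice to show that $|\widehat U_n|^2$ is almost conserved. The angular distribution of energy at time $t$ is therefore controlled by the weighted norm at the much earlier time $t^c$. This gives \emph{sharp} bounds, with loss $t^{Cc\eta}$, up to remainders which are small in $L^2$. The same bounds follow at low frequencies from an integral over backward light cones. A normal form then bounds the weighted norm by $t^{Cc\eta}$, which closes the bootstrap if $c$ is small.

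\subsection{Outline of the paper}

Section~\ref{sec:gauge} introduces the gauge and the decomposition, and Section~\ref{sec:lin} collects linear and bilinear estimates. The crude bounds are proved in Section~\ref{sec:crude}, the sharp bounds in Section~\ref{sec:sharp}, and the weighted estimate in Section~\ref{sec:weight}. We deduce the main results in Section~\ref{sec:proofs}. The local theory is in Appendix~\ref{sec:local}.

\section{The gauge and the decomposition}\label{sec:gauge}

\subsection{Preliminaries}

We fix a small $c>0$ and put
\[
\eta=c^7,\qquad\delta=c^8,\qquad N=\lceil c^{-8}\rceil .
\]
Constants $C$ in exponents are absolute, and $c$ is chosen small in terms of them and of $\kappa$. Constants implicit in $\lesssim$ may depend on $c$, and $T_1$ is chosen last. The time $t$ usually lies in an interval $J\subset[T,2T]$ with $T\ge T_0$. We write
\[
A\cru B\ \text{ if }A\lesssim T^{C\eta}B\quad\text{(crude)},\qquad A\shp B\ \text{ if }A\lesssim T^{C\delta}B\quad\text{(sharp)}.
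\]
The multiplier with symbol $\hat\xi=\xi/|\xi|$ is $\hat D$. We put $\sL=\partial_t-i|D|$, $v^+=v$ and $v^-=\bar v$. The function $\chi$ is a radial cutoff equal to $1$ near $0$. In formulas, $O(1)$ denotes a smooth function of $h$, and $O(h)$ one which vanishes at $h=0$.

\subsection{The reduced equations}

Let $g=\mathbf m+h$ and $\Gamma_\beta(h,\partial h)=g^{\sigma\tau}(\partial_\sigma h_{\tau\beta}-\frac12\partial_\beta h_{\sigma\tau})$. Then
\begin{equation}\label{eq:ricci}
2\,\mathrm{Ric}_{\alpha\beta}=-g^{\sigma\tau}\partial_\sigma\partial_\tau h_{\alpha\beta}+\partial_\alpha\Gamma_\beta+\partial_\beta\Gamma_\alpha+F_{\alpha\beta}(h)(\partial h,\partial h).
\end{equation}
Here the symmetric bilinear form $F(h)$ is a linear combination of contractions with $g^{-1}\otimes g^{-1}$.

For $\om\in\mathbb S^2$, let $l=l(\om)$ be the null covector $(1,\om)$. For a symmetric matrix $e$, let $(\Lambda(\om)e)_\beta=l^\sigma e_{\sigma\beta}-\frac12l_\beta\tr e$, where indices are raised with $\mathbf m$. The map $\Lambda(\om)$ is onto, so the Euclidean orthogonal projection $\Pi(\om)$ onto its kernel is smooth in $\om$. The next lemma is the weak null condition of \cite{LR03}.

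\begin{lemma}\label{lem:weak}
There is a symmetric bilinear form $\mathfrak p$ such that, for all $\om$ and all $e,e'\in\ker\Lambda(\om)$,
\[
F_{\alpha\beta}(0)(l\otimes e,l\otimes e')=l_\alpha l_\beta\,\mathfrak p(e,e'),\qquad e^{\alpha\beta}l_\alpha l_\beta=0 .
\]
\end{lemma}

\begin{proof}
Whenever $l$ is contracted with $e$ or $e'$, use $l^\sigma e_{\sigma\beta}=\frac12l_\beta\tr e$. Eventually the two factors $l$ are either contracted with each other, which gives zero, or carry the two free indices. In the second case the remaining factor is a multiple of $e^{\sigma\tau}e'_{\sigma\tau}$ or of $\tr e\tr e'$.
\end{proof}

Our unknowns are $h$ and a second symmetric matrix $\pi$. Put $\cD h=(\pi,\nabla h)$ and
\begin{equation}\label{eq:V}
V_\beta=\tfrac12\sum_{j=1}^3(1-\chi(tD))\,\partial_j\Delta^{-1}\,\mathfrak p(\cD_jh,\cD_\beta h).
\end{equation}
We impose the gauge condition $\Gamma(h,\partial h)=g^{00}V$, and solve
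\begin{equation}\label{eq:red}
\begin{aligned}
\partial_th&=\pi+dt\otimes V+V\otimes dt,\\
g^{\sigma\tau}\partial_\sigma\partial_\tau h_{\alpha\beta}&=\partial_\alpha(g^{00}V_\beta)+\partial_\beta(g^{00}V_\alpha)+F_{\alpha\beta}(h)(\partial h,\partial h).
\end{aligned}
\end{equation}
This choice has two useful features. First, $\Gamma(h,\partial h)=\Gamma(h,\cD h)+g^{00}V$, so the gauge condition reads $\Gamma(h,\cD h)=0$. Thus the usual wave coordinate data serve as data for $(h,\pi)$. Second, $\partial_tV$ cancels from the second equation.

Set $W=\pi+i|D|h$, where $|D|h=\sum_\la|D|h_\la$. Dividing by $g^{00}$, we obtain
\begin{equation}\label{eq:W}
\sL W=\cN:=\gamma(h)\cdot\nabla\cD h+\cS(W,W)+G,
\end{equation}
where
\begin{align*}
\gamma(h)\cdot\nabla\cD h&=-(2g^{0j}\partial_j\pi+g^{jk}\partial_j\partial_kh)/g^{00}-\Delta h,\\
\cS(W,W)_{\alpha\beta}&=i|D|\big(l_\alpha(\hat D)V_\beta+l_\beta(\hat D)V_\alpha\big)-F_{\alpha\beta}(0)(\cD h,\cD h),\\
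G&=O(h)\,\cD h\,\cD h+O(h)\nabla V+O(1)V\cD h+O(1)VV .
\end{align*}
We write $\gamma=\gamma_1+\gamma_2$, with $\gamma_1$ linear and $\gamma_2$ vanishing to second order. Note that
\begin{equation}\label{eq:Dh}
\cD h=\tfrac12\sum_{\iota=\pm}l(\iota\hat D)\otimes W^\iota .
\end{equation}
Hence $\cS$ and $V=\cV(W,W)$ are given by symmetric real-bilinear forms in $W$.

Write $\Pi=\Pi(\hat D)$. For a vacuum solution in this gauge we have
\begin{equation}\label{eq:defect}
(1-\Pi)W=|D|^{-1}\mathcal R\cY,\qquad\cY=O(h)\nabla\cD h+O(1)\cD h\,\cD h,
\end{equation}
where $\mathcal R$ is a homogeneous multiplier of order zero. Indeed, the real part of $\Lambda(\hat D)W$ is $\Gamma(0,\cD h)$, which equals $O(h)\cD h$ by the gauge condition. The imaginary part of $-|D|\Lambda(\hat D)W$ is the time derivative of $\Gamma(0,\cdot)$ along the free wave with data $(h,\pi)$. By the linearization of \eqref{eq:ricci}, this derivative is a combination of $\nabla\Gamma(0,\cD h)$ and of the linearized constraints. The latter have the form $\cY$ because the full constraints hold.

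\subsection{A linear equation for the individual sources}

For a complex symmetric matrix $U(x)$, put $\phi=|D|^{-1}\im U$ and $\cD\phi=(\re U,\nabla\phi)$. Write $v^{(\mu)}=v_{<\mu}+\frac12v_\mu$, and set $\cV U=2\sum_\mu\cV(W^{(\mu)},U_\mu)$, so that $\cV W=V$. Let $E$ be a smooth function of $z=(h,\cD h,\nabla\cD h,V,\nabla V)$ with $E(0)=0$. Following Meyer \cite{Mey}, we put
\[
E[U]=\sum_\mu\int_0^1dE(z_{<\mu}+sz_\mu)\,ds\cdot\big(\phi_\mu,\cD\phi_\mu,\nabla\cD\phi_\mu,P_\mu\cV U,\nabla P_\mu\cV U\big).
\]
For $U=W$ this sum telescopes to $E(z)$.

Let $\cT(W,U)=2\cS(W,U)+\gamma_1(\phi)\cdot\nabla\cD h$, regarded as a bilinear form in which $\cD h$ is computed from the first argument. Define the real-linear operators
\begin{align*}
\cA U&=\sum_\mu\Big(\gamma_1(h^{(\mu)})\cdot\nabla\cD\phi_\mu+\cT(\Pi W^{(\mu)},\Pi U_\mu)\Big),\\
\cC U&=\big(G+\gamma_2(h)\cdot\nabla\cD h\big)[U]+\sum_\mu\cT\big((1-\Pi)W^{(\mu)},\Pi U_\mu\big)\\
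&\qquad+\sum_\mu\cT\big(W^{(\mu)},|D|^{-1}\mathcal RP_\mu\cY[U]\big).
\end{align*}
By \eqref{eq:defect}, $\cA W+\cC W=\cN$. Thus $W$ solves the linear equation
\begin{equation}\label{eq:U}
\sL U=\cA U+\cC U .
\end{equation}

\begin{prop}\label{prop:local}
For data as in Theorem~\ref{thm:out}, the system \eqref{eq:red} has a unique local solution for which
\begin{equation}\label{eq:locnorm}
\sup_{x\in\R^3,\ d\ge1}\big(d^{-3/4}\|h\|_{L^2(B(x,d))}+d^{-1/4}\|\cD h\|_{H^N(B(x,d))}\big)
\end{equation}
is bounded. It is a vacuum metric satisfying the gauge condition, and it continues as long as \eqref{eq:locnorm} stays bounded and $\|h\|_{L^\infty}$ stays small.

Let $U_n$ solve \eqref{eq:U} with data $(e^{iT_0|D|}f_n)(\cdot-p_n)$. Then $W=\sum_nU_n$, and the functions $a_n^{-1}\|e^{-it|D|}U_n(t,\cdot+p_n)\|_{X^{10}}$ of $t$ are locally equicontinuous.
\end{prop}

We postpone the proof to Appendix~\ref{sec:local}.

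\subsection{The null structure}

Given signs $\iota_1,\iota_2$, let $B_m(v,w)$ be the bilinear multiplier with symbol $m(\xi_1,\xi_2)$, applied to $(v^{\iota_1},w^{\iota_2})$. Put $\xi_0=\xi_1+\xi_2$, $\iota_0=+$, and
\[
k_j=\iota_j|\xi_j|,\qquad\om_j=\xi_j/k_j,\qquad\Phi=k_1+k_2-k_0 .
\]
If $m$ is independent of time, then
\begin{equation}\label{eq:nf}
B_{i\Phi m}(v,w)=\sL B_m(v,w)-B_m(\sL v,w)-B_m(v,\sL w).
\end{equation}

We localize to $|\xi_j|\sim\la_j$, always with $\la_0,\la_1\lesssim\la_2$, and we put $\la_*=\min(\la_0,\la_1)$. A symbol with this support is \emph{regular} if it is a smooth function of the $\om_j$ and the $|\xi_j|/\la_j$, with uniform bounds. The operator $\cA$ is a sum of \emph{blocks}
\begin{equation}\label{eq:block}
\frac{\la_2}{\la_1}B_m(W_{\la_1},U_{\la_2}),
\end{equation}
in which $m$ is regular and is a finite sum of products of functions of the single variables $\xi_j$.

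\begin{lemma}\label{lem:null}
If $\la_0\gg1/T$, the symbol in \eqref{eq:block} is independent of time and has the form $m=m_1+m_2(1-\Pi(\om_1))$. Here $m_1$ and $m_2$ are regular, the projection acts on the first argument, and $m_1$ vanishes on the diagonal $\om_0=\om_1=\om_2$.
\end{lemma}

\begin{proof}
The cutoff in \eqref{eq:V} is absent at these frequencies. The two terms containing $\gamma_1$ carry a factor $e^{\alpha\beta}l_\alpha l_\beta$, with $e\in\ker\Lambda(\om_1)$ and $l=l(\om_2)$, or with the indices $1,2$ exchanged. By \eqref{eq:V} and \eqref{eq:Dh}, the symbol of $\cS$ on the diagonal is
\[
\tfrac14l_\alpha l_\beta\,\mathfrak p(e,e')-\tfrac14F_{\alpha\beta}(0)(l\otimes e,l\otimes e').
\]
All these expressions vanish on the diagonal by Lemma~\ref{lem:weak}.
\end{proof}

\section{Linear and bilinear estimates}\label{sec:lin}

\subsection{Decay}

We use two standard facts. The kernel of $e^{it|D|}P_\la$ is bounded, for every $j$, by
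\begin{equation}\label{eq:kernel}
C_j\la^3\jb{\la t}^{-1}\jb{\la(|x|-t)}^{-j}.
\end{equation}
Also, if $\Omega\subset\mathbb S^2$ is a cap of radius $\theta$, then
\begin{equation}\label{eq:cap}
\|u\|_{L^2(\Omega)}\lesssim\theta\log(2+1/\theta)\|u\|_{H^1(\mathbb S^2)}.
\end{equation}
We note that $e^{it|D|}x=(x+t\hat D)e^{it|D|}$. The rotation fields commute with $e^{it|D|}$ and with the Fourier transform, and their action on $f_\la$ is bounded in $L^2$ by $\|f\|_\la$.

\begin{lemma}\label{lem:decay}
For $t\ge1$, $d>0$ and $x\in\R^3$,
\[
\|e^{it|D|}f_\la\|_{L^2(B(x,d))}\lesssim\frac{d\,\log(2+t\la)}{t+d+\la^{-1}+|x|}\,\|f\|_\la .
\]
\end{lemma}

\begin{proof}
By Bernstein's inequality we may assume $d\ge1/\la$, and by unitarity we may assume $d\ll t+|x|$. Suppose that $||x|-t|\ge(t+|x|)/10$. By \eqref{eq:kernel}, the part of $f_\la$ in the ball of radius $(t+|x|)/100$ contributes a rapidly decaying term. The remaining part has norm $\lesssim(\la(t+|x|))^{-1}\|f\|_\la$. In the other case, $B(x,d)$ lies in a cone of aperture $O(d/t)$, and we apply \eqref{eq:cap} on each sphere about the origin.
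\end{proof}

\subsection{Products}

We measure decay by the Morrey norms
\[
[v]_\nu=\sup_x\nu\|v\|_{L^2(B(x,1/\nu))},\qquad[v]=\sup_{\nu>0}[v]_\nu .
\]
Let $\|\cdot\|_*$ be either the $L^2$ norm or $\sup_x\|\cdot\|_{L^2(B(x,d))}$ with $d\gtrsim1/\la$. Then
\begin{gather}
\|P_\la(vw)\|_*\lesssim\la^{1/2}[v]_\la\|w\|_*,\label{eq:prod1}\\
\|v_\la\|_{L^\infty}\lesssim\la^{1/2}[v_\la]_\la,\qquad\|v_\la w\|_*\lesssim\la^{1/2}\|v_\la\|_*[w]_\la .\label{eq:prod2}
\end{gather}
To see this, let $\psi=\la^3\jb{\la x}^{-10}$. By Cauchy--Schwarz, $|P_\la(vw)|^2\lesssim(\psi*|v|^2)(\psi*|w|^2)$ and $|v_\la|^2\lesssim\psi*|v_\la|^2$, while $\psi*|v|^2\lesssim\la[v]_\la^2$. The estimate \eqref{eq:prod1} also holds for the norm $[\cdot]$, by Bernstein's inequality, and for $\|\jb{\rho x}\cdot\|$ if $\rho\lesssim\la$.

As independent frequency variables we use $\xi_2$ and the vector $\xi_*\in\{\xi_0,\xi_1\}$ of size $\la_*$. The third vector has size $\sim\la_2$. Let $0<\theta\le1$. A symbol is \emph{$\theta$-adapted} if it has the following two properties.
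\begin{enumerate}
\item[(i)] On its support, the lines spanned by $\xi_*$ and $\xi_2$ make an angle $O(\theta)$.
\item[(ii)] Near each common axis it obeys the derivative bounds of a bump function on a product of boxes $\la_*\times(\la_*\theta)^2$ and $\la_2\times(\la_2\theta)^2$ along that axis.
\end{enumerate}
Regular symbols are $1$-adapted.

\begin{lemma}\label{lem:bil}
If $m$ is $\theta$-adapted, then
\[
\|B_m(v,w)\|\lesssim\la_*^{1/2}\min\big([v]_{\la_*}\|w\|,\ \|v\|[w]_{\la_*}\big).
\]
Moreover, $B_m=\sum_\om B_\om$, where $\om$ runs over a $\theta$-net of $\mathbb S^2$, and the frequencies in $B_\om$ lie within an angle $O(\theta)$ of $\pm\om$. The kernel of $B_\om$ decays rapidly beyond the scale $1/(\la_*\theta)$, and $[B_\om(v,w)]\lesssim\la_*^{1/2}[v][w]$.
\end{lemma}

\begin{proof}
Use a partition of unity in $\hat\xi_2$. In $B_\om$ we may replace $v,w$ by projections $v_\om,w_\om$ to slightly larger sectors, and these projections have uniformly integrable kernels. Expand the symbol as a Fourier integral in $(\xi_*,\xi_2)$. This writes $B_\om$ as an integrable superposition of translates of $v_\om\,w_\om(\cdot-y)$, projected to frequency $\sim\la_0$. Now apply \eqref{eq:prod1} if $\la_*=\la_0$, and \eqref{eq:prod2} if $\la_*=\la_1$. For the sum over $\om$, note that the outputs have boundedly overlapping Fourier supports, that $\sum\|v_\om\|^2\lesssim\|v\|^2$, and that $\sum\|w_\om\|^2\lesssim\|w\|^2$.
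\end{proof}

\begin{lemma}\label{lem:res}
Let $m$ be regular and vanish to order $j\in\{1,2\}$ on the diagonal, and let $T\la_*\ge1$. Then
\[
m=(T\la_*)^{-j/2}(m'+iT\Phi\,m''),
\]
where $m'$ and $m''$ are sums of $O(\log(2+T\la_*))$ symbols, each $\theta$-adapted for some $\theta\gtrsim(T\la_*)^{-1/2}$.
\end{lemma}

\begin{proof}
The relation $k_0\om_0=k_1\om_1+k_2\om_2$ gives
\begin{equation}\label{eq:angles}
k_1(\om_1-\om_0)+k_2(\om_2-\om_0)+\Phi\om_0=0 .
\end{equation}
Squaring the same relation gives
\begin{gather*}
\Phi(2k_0+\Phi)=k_1k_2|\om_1-\om_2|^2,\\
\Phi(2k_1-\Phi)=k_0k_2|\om_0-\om_2|^2,\qquad\Phi(2k_2-\Phi)=k_0k_1|\om_0-\om_1|^2 .
\end{gather*}
Hence $|\Phi|\gtrsim\la_*\vartheta^2$, where $\vartheta^2=\sum_{a<b}|\om_a-\om_b|^2$.

Decompose $m$ smoothly into a piece with $\vartheta\lesssim(T\la_*)^{-1/2}$, which gives $m'$, and pieces with $\vartheta\sim\theta$ for the larger dyadic $\theta$. Each of the latter is $\theta^j$ times a $\theta$-adapted symbol. On its support, $\la_*\theta^2/\Phi$ obeys the bounds (ii). For small $\theta$ this follows from the first quadratic identity if $\la_*=\la_1$, and from the second if $\la_*=\la_0$, because $|\Phi|\lesssim\la_2\theta$ by \eqref{eq:angles}. For $\theta\sim1$ it follows by differentiating $\Phi$. Finally, $\theta^{j-2}/\la_*\lesssim T(T\la_*)^{-j/2}$.
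\end{proof}

\section{Crude estimates}\label{sec:crude}

Until the end of Section~\ref{sec:weight}, we assume that the solution exists on $[T_0,T_*]$ and that
\begin{equation}\label{eq:boot}
\|e^{-it|D|}U_n(t,\cdot+p_n)\|_{X^{10}}\le a_nt^\eta\qquad\text{for all $n$ and all }t\in[T_0,T_*].
\end{equation}
When we consider a single source, we translate its center to the origin and write $U=a_n^{-1}U_n$ and $f=e^{-it|D|}U$. All estimates are uniform in $n$.

\subsection{The coefficients}

By \eqref{eq:sparse}, $\sum_na_n(R+|x-p_n|)^{-1}\lesssim R^{\delta-1}$ for $R\ge T_0$. Lemma~\ref{lem:decay} therefore gives
\begin{equation}\label{eq:Wball}
\|W_\la\|_{L^2(B(x,d))}\cru\la^{1/2}\jb\la^{-9}\,d\,(T+d+\la^{-1})^{2\delta-1}.
\end{equation}
In particular,
\begin{equation}\label{eq:Wcrude}
\begin{aligned}{}
[W_\la]_\nu&\cru T^{-1}\la^{1/2}\jb\la^{-9}\min(1,T\la,T\nu)^{3/4},\\
\|W_\la\|_{L^\infty}&\cru T^{-1}\la\jb\la^{-9}\min(1,T\la)^{3/4}.
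\end{aligned}
\end{equation}
Thus $\|h\|_{L^\infty}+[\cD h]\cru T^{-1}$. By \eqref{eq:prod1}, $[V_\la]\cru T^{-2}\la^{-1/2}\jb\la^{-7}$, and $V_\la=0$ unless $\la\gtrsim1/T$.

Up to multipliers of order zero, $\cN$ and $\cY$ are sums of terms
\begin{equation}\label{eq:terms}
\nabla(O(h)\cD h),\quad O(1)\cD h\,\cD h,\quad\nabla(O(h)V),\quad O(1)V\cD h,\quad O(1)VV .
\end{equation}
By \eqref{eq:prod1} and the Leibniz rule,
\begin{equation}\label{eq:Ncrude}
[\cN_\la]+[\cY_\la]\cru T^{-2}\la^{1/2}\jb\la^{-6}.
\end{equation}
The terms containing $V$ are smaller by a further factor $T^{-1/2}$, because $[V]\cru T^{-3/2}$. By \eqref{eq:defect}, the Morrey bound for $(1-\Pi)W_\la$ gains a factor $(T\la)^{-1}$ over $T^{-1}\la^{1/2}$.

Put $|v|_\natural=\|v\|_{L^\infty}+T^{-1/2}[v]$ and $\underline\mu=\min(1,\mu)$. Summing over frequencies, we find for $j=0,1$ that
\begin{equation}\label{eq:trunc}
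\begin{gathered}
|h_{\le\mu}|_\natural\cru T^{-1},\qquad|\nabla^j\cD h_{\le\mu}|_\natural\cru T^{-1}\underline\mu^{j+1},\\
|\nabla^jV_{\le\mu}|_\natural+|\nabla^j(1-\Pi)W_{\le\mu}|_\natural\cru T^{-2}\underline\mu^j .
\end{gathered}
\end{equation}
These bounds are stable under multipliers of order zero. Finally, the $L^\infty$ bound in \eqref{eq:Wcrude} gives, for any $Z$ and for $0\le\rho\le\la$,
\begin{equation}\label{eq:Atriv}
\|\jb{\rho x}P_\la\cA Z\|\cru T^{-1}\sum_{\mu\gtrsim\la}\mu\|\jb{\rho x}Z_\mu\|.
\end{equation}
The term with index $\mu$ bounds the blocks with $\la_2=\mu$.

\subsection{The cubic terms}

We split $\cC=\cC_0+\cC_1$, where
\[
\cC_1U=\sum_\mu\int_0^1\gamma_2(h_{<\mu}+sh_\mu)\,ds\cdot\nabla\cD\phi_\mu .
\]
Put $e(\la,\mu)=(\mu/\la)^{N+5}$ for $\mu\le\la$, and $e(\la,\mu)=\log(2\mu/\la)\jb\mu/\jb\la$ for $\mu>\la$.

\begin{lemma}\label{lem:cubic}
For $0\le\rho\le\la$,
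\[
\|\jb{\rho x}P_\la\cC_0U\|\cru T^{-2}\min(1,T\la)^{1/2}\sum_\mu e(\la,\mu)\|\jb{\rho x}U_\mu\|.
\]
The same bound holds for $\cC_1$, with $\mu U_\mu$ in place of $U_\mu$.
\end{lemma}

\begin{proof}
Suppose that $|\nabla^jb|_\natural\cru A\mu^j$ for $j\le N+11$. The $L^\infty$ bound, \eqref{eq:prod1}, and differentiation when $\la\gg\mu$ give
\begin{equation}\label{eq:step}
\|\jb{\rho x}P_\la(bv_\mu)\|\cru A\min(1,T\la)^{1/2}\min(1,\mu/\la)^{N+10}\|\jb{\rho x}v_\mu\|.
\end{equation}
Our coefficients are smooth functions of small quantities of frequency $\lesssim\mu$. Differentiating them therefore costs only powers of $\mu$, and the exponent in $\cru$ does not depend on $N$.

We read off the values of $A$ from \eqref{eq:trunc}, recalling that $V_{\le\mu}=0$ unless $\mu\gtrsim1/T$.
\begin{itemize}
\item In $\cC_0$, the coefficients of $\mu\phi_\mu$ and of $\cD\phi_\mu$ have $A=T^{-2}$. So do the coefficients in $\cC_1$.
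\item In $\cC_0$, the coefficients of $\mu P_\mu\cV U$ have $A=T^{-1}$, and those of $P_\mu\cY[U]$ have $A=T^{-1}\jb\mu^{-1}$.
\item The coefficients of $U_\mu$ have $A=T^{-1}$ in $|D|\cV U$, and $A=T^{-1}\mu$ in $\cY[U]$.
\end{itemize}
Now apply \eqref{eq:step} once or twice, and sum over the intermediate frequency. A multiplier at a frequency $\nu<\rho$ costs a factor $\rho/\nu$, which is absorbed by the gain $(\nu/\la)^{N+10}$.
\end{proof}

\subsection{High frequencies}

The rate $T^{-1+C\eta}$ is too slow for Gr\"onwall's inequality, so we need the null structure at top order. Fix an absolute constant $C_0$ so large that the preceding estimates hold with $\lesssim$ when each decay factor $T^{-1}$ is replaced by $\epsilon=T^{-1+C_0\eta}$. Put $\ell=T^{(C_0+1)\eta}$, so that $\epsilon/\ell=T^{-1-\eta}$.

\begin{lemma}\label{lem:avg}
Let $b(t,x,\om)=\sum_\iota m_\iota(\om,\iota\hat D)W^\iota$, where the $m_\iota$ are smooth on $\mathbb S^2\times\mathbb S^2$ and $m_\iota(\om,\om)\Pi(\om)=0$. Then on $J$ there are $q$ and $r$ with
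\[
(\partial_t-\om\cdot\nabla)q=b+r,\qquad|r|\lesssim T^{-1-\eta},\qquad\|\partial_\om^j(q,r)\|_{W^{2,\infty}_x}\lesssim\epsilon\,\ell^{C(j+1)}.
\]
\end{lemma}

\begin{proof}
We remove three pieces of $b$ and put them into $r$: the part containing $(1-\Pi)W$, the frequencies $|\xi_1|\lesssim1/\ell$, and the sector $|\om_1-\om|\lesssim1/\ell$. The first is $O(\epsilon^2)$ and the second is $O(\epsilon/\ell)$. In the third, the multiplier on each dyadic piece has a kernel of $L^1$ norm $O(1/\ell)$, so this piece is $O(\epsilon/\ell)$ as well.

Define $q$ by dividing the remaining multiplier by $ik_1(1-\om\cdot\om_1)$, which has modulus $\gtrsim\ell^{-3}$. By \eqref{eq:W} and \eqref{eq:Ncrude}, the resulting error is $O(\epsilon^2\ell^C)$.
\end{proof}

We use Bony's paradifferential operators $\Op(a)$; see \cite[Chapters 5 and 6]{Met}. If a symbol of order $m$ is $W^{2,\infty}$ in $x$, then $\Op(a)$ has order $m$. Compositions and adjoints are given by the first one or two terms of the usual expansions, with remainders of order lower by one or two. The operator norms depend on a number of $\xi$-derivatives which is independent of the Sobolev index.

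\begin{prop}\label{prop:high}
For $\la\ge1$, we have $\|f(t)\|_\la\lesssim t^{C\eta N}\la^{1-N}$.
\end{prop}

\begin{proof}
We estimate $u=U$ and then $u=x_jP_{\ge1}U$ in $H^N$. Put $H=T^2$ in the first case and $H=T^2+\|U\|_{H^N}$ in the second. Then $\|u\|\lesssim H$ by \eqref{eq:boot}. Call a term \emph{admissible} if its $H^N$ norm is
\[
\lesssim\epsilon^2\|u\|_{H^N}+\epsilon\|u\|_{H^{N-1}}+H .
\]
The contribution of $\cC_0$ is admissible by Lemma~\ref{lem:cubic}. So are the contributions of frequencies $\lesssim1$ and the commutators with $x_jP_{\ge1}$. Changing the frequency truncation of a coefficient, or commuting a coefficient with a multiplier of order zero, produces an operator of order $-1$ and norm $O(\epsilon)$. Hence, modulo admissible terms,
\[
\sL u=\Op(\sigma_1+\sigma_0)u+\Op(\sigma_1'+\sigma_0')\bar u .
\]
The scalar first-order symbols $\sigma_1,\sigma_1'$ are those of $\gamma(h)\cdot\nabla\cD\phi$. The symbols $\sigma_0,\sigma_0'$ have order zero and come from $\cS$. By Lemma~\ref{lem:null}, $\sigma_0$ satisfies the hypothesis of Lemma~\ref{lem:avg} with $\om=\hat\xi$.

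Let $\tau_\pm\approx\pm|\xi|$ be the roots of $g^{00}\tau^2+2g^{0j}\tau\xi_j+g^{jk}\xi_j\xi_k=0$. Adding $\Op(s_0)\bar u$ to $u$, with $s_0=(|\xi|+\tau_-)/(|\xi|-\tau_-)=O(h)$, diagonalizes the principal part. The new terms of order zero either have size $\epsilon^2$ or act on $\bar u$. Let $\sigma_0''$ be the resulting coefficient of $\bar u$. We remove it by adding $\Op(\sigma_0''/(2i|\xi|))\bar u$. This produces an unknown $u'=u+O(\epsilon)\bar u$ such that, modulo admissible terms,
\[
\partial_tu'=\Op(i\tau_++\sigma_0)u'.
\]

Let $Z=\jb D^Nu'$. Since $\tau_+$ is real, the symbolic calculus gives
\[
\tfrac d{dt}\|Z\|^2=\re\jb{\Op(b)Z,Z}
\]
up to the pairing of $Z$ with $\jb D^N$ of an admissible term. Here $b$ is a linear combination, with coefficients $O(N)$, of
\[
\sigma_0,\qquad\sigma_0^*,\qquad|\xi|^{-2}\xi\cdot\nabla_x\tau_1,\qquad\nabla_x\cdot\nabla_\xi\tau_1,
\]
and $\tau_1=-\frac12|\xi|h^{\alpha\beta}l_\alpha(\hat\xi)l_\beta(\hat\xi)$ is the linear part of $\tau_+$. The last two symbols also satisfy the hypothesis of Lemma~\ref{lem:avg}. Indeed, by \eqref{eq:Dh}, $\nabla_x$ produces a factor $\om_1$. When $\om_1=\hat\xi$, both symbols are therefore multiples of $e^{\alpha\beta}l_\alpha l_\beta$, the second by Euler's identity.

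Take $q$ from Lemma~\ref{lem:avg}, and put $E=\|Z\|^2-\re\jb{\Op(q)Z,Z}$. Then $E=(1+O(T^{-1/2}))\|u\|_{H^N}^2$. Because $\tau_+-|\xi|$ is scalar, its commutator with $\Op(q)$ has order zero and norm $O(\epsilon^2\ell^C)$. In $E'$, the symbol $b$ is thus replaced by $-r$, which we may take Hermitian. Write $C'T^{-1-\eta}+r$, for $C'$ large, as the square of a Hermitian symbol. We obtain
\[
E'\lesssim T^{-1-\eta}\|u\|_{H^N}^2+\big(\epsilon\ell^C\|u\|_{H^{N-1}}+H\big)\|u\|_{H^N}\lesssim T^{-1-\eta}E+T^{C\eta N}H^2 .
\]
The last step uses interpolation between $H^N$ and $L^2$, together with $\eta N\ge1$.

Iterating over dyadic intervals gives $\|u\|_{H^N}\lesssim t^{C\eta N}$ in both cases. Finally, $\|f\|_\la\lesssim\la(t\|U_\la\|+\|xU_\la\|)$.
\end{proof}

From now on, a factor $\jb\la^{-*}$ means that the estimate holds with $\jb\la^{-j}$ for each fixed $j$. Only $j$ below an absolute bound will be needed, so exponents remain absolute. Use \eqref{eq:boot} for $\la\le t^{C\eta}$, and Proposition~\ref{prop:high} for larger $\la$. This gives
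\begin{equation}\label{eq:fcrude}
\|f\|_\la\cru\la^{1/2-\delta}\jb\la^{-*}.
\end{equation}
Hence \eqref{eq:Wball}, \eqref{eq:Wcrude} and \eqref{eq:Ncrude} hold with $\jb\la^{-*}$. Since $\|\jb{\la x}U_\mu\|\lesssim(1+T\la+\la/\mu)\|f\|_\mu$, Lemma~\ref{lem:cubic} yields
\begin{equation}\label{eq:Ccrude}
\|P_\la\cC U\|+\frac{\|e^{-it|D|}\cC U\|_\la}{1+T\la}\cru T^{-2}\min(1,T\la)^{1/2}\log(2+1/\la)\jb\la^{-*}.
\end{equation}
Together with \eqref{eq:Atriv}, this shows that $\|\sL U_\la\|\cru T^{-1}\jb\la^{-*}$.

\section{Sharp estimates}\label{sec:sharp}

\subsection{Almost conservation of the spectrum}

\begin{lemma}\label{lem:cons}
Let $T^{-c}\lesssim\la_0\lesssim T^c$. Let $a(\xi)$ be a Hermitian matrix supported in $|\xi|\sim\la_0$, with $|\partial^ja|\lesssim T^{3cj}$. Suppose that on $J$
\[
\|Z_\mu\|+T\|\sL Z_\mu\|\lesssim T^c\jb\mu^{-5}\qquad\text{for all }\mu\gtrsim\la_0 .
\]
Then $\big|\re\int_J\jb{a(D)\cA Z,Z}\,dt\big|\lesssim T^{-1/5}$.
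\end{lemma}

\begin{proof}
Consider first the blocks with $\la_1\ge T^{-1/2}$, for which $T\la_*\ge T^{1/2}$. By Lemma~\ref{lem:bil}, such a block with any adapted symbol has norm $\cru T^{-1}\la_2\|Z_{\la_2}\|$. The part containing $(1-\Pi)W$ gains $(T\la_1)^{-1}$. To the other part we apply Lemma~\ref{lem:res} with $j=1$, use \eqref{eq:nf}, and integrate $\sL$ by parts onto $a(D)Z$. Each occurrence of $\sL$ gains $T^{-1}$, by \eqref{eq:Ncrude} or by hypothesis. These blocks therefore contribute $O(T^{-1/4+Cc})$.

For $\la_1<T^{-1/2}$, the terms coming from $\cT$ have coefficients $\cru T^{-3/2}$. The remaining terms add up to a finite sum of expressions
\[
b\,\big(is(D)Z+s'(D)\bar Z\big).
\]
Here $s$ and $s'$ are scalar symbols of order one, $s$ is real, and $b$ is a component of $h_{<T^{-1/2}}$. Thus $b$ is real, $|b|\cru T^{-1}$ and $|\partial b|\cru T^{-3/2}$. At frequencies $\sim\la_0$, commuting $b$ with any of our multipliers costs $T^{-3/2+Cc}$.

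The term with $s$ is skew-adjoint up to such commutators. For the term with $s'$, we have
\[
\tfrac d{dt}\jb{b\,s'(D)|D|^{-1}\bar Z,a(D)Z}=-2i\jb{b\,s'(D)\bar Z,a(D)Z}+O(T^{-3/2+Cc}).
\]
Hence these terms contribute $O(T^{-1/2+Cc})$.
\end{proof}

We apply the lemma to $Z=U$ and use \eqref{eq:Ccrude}. For $t_1,t_2\in J$, we get
\begin{equation}\label{eq:cons}
\big|\jb{a(D)f(t_2),f(t_2)}-\jb{a(D)f(t_1),f(t_1)}\big|\lesssim T^{-1/5}.
\end{equation}

\subsection{Absence of focusing}

\begin{lemma}\label{lem:core}
Let $t^{-c^2}\le\la\le t^{c^2}$ and $\rho=t^{c^3}$. Then $U_\la(t)=U_\la^\circ+U'_\la$, where
\[
\sup_{\om\in\mathbb S^2}\int_0^\infty|U^\circ_\la(r\om)|^2r^2\,dr\shp\la\jb\la^{-*},\qquad\|U'_\la\|\cru\rho^{-1}\la^{1/2}\jb\la^{-*}.
\]
Moreover, $|U^\circ_\la(x)|\lesssim(t+|x|)^{-100}$ when $||x|-t|\ge\rho^2/\la$.
\end{lemma}

\begin{proof}
Let $s=\max(T_0,t^c)$. Then $\|f(s)\|_\la\shp\la^{1/2}\jb\la^{-*}$. This is the hypothesis on the data if $s=T_0$. If $s=t^c$, it follows from \eqref{eq:fcrude}, because $s^{C\eta}=t^{C\delta}$.

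Let $a$ be the symbol of $P_\la^2$, multiplied by a cutoff to a cone of aperture $\sim1/\rho$. We can use this symbol in \eqref{eq:cons} on every dyadic interval between $s$ and $t$. Applying \eqref{eq:cap} to $\widehat{f_\la}(s)$, we get for every $\om$
\begin{equation}\label{eq:sector}
\rho^2\int_{|\hat\xi-\om|\lesssim1/\rho}|\widehat{f_\la}(t)|^2\,d\xi\lesssim(\log t)^2\|f(s)\|_\la^2+\rho^2s^{-1/5}\shp\la\jb\la^{-*}.
\end{equation}

Let $\varphi$ be a Schwartz function with $\varphi(0)=1$ and with $\widehat\varphi$ supported in the unit ball. Put $u=\varphi(\la x/\rho)f_\la(t)$ and $U_\la^\circ=e^{it|D|}u$. Then $\|f_\la-u\|\lesssim\rho^{-1}\|f\|_\la$, and the decay away from the cone follows from \eqref{eq:kernel}.

The value $|\widehat u(\xi)|^2$ is bounded by a constant times the average of $|\widehat{f_\la}|^2$ over $B(\xi,\la/\rho)$. Hence $\int_0^\infty|\widehat u(k\om)|^2k^2\,dk$ is bounded by the left side of \eqref{eq:sector}. For $r\sim t$, stationary phase on the sphere gives
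\[
U^\circ_\la(r\om)=\frac{\mathrm{const}}r\sum_\pm\pm\int_0^\infty e^{ik(t\pm r)}\,\widehat u(\pm k\om)\,k\,dk+O(t^{-2+Cc^2}).
\]
Plancherel's theorem in $r$ finishes the proof.
\end{proof}

We call $U^\circ_\la$ the \emph{core} of $U_\la$. To record such decompositions, put $\|v\|_\loc=\sup_x\|v\|_{L^2(B(x,T^4))}$, and define the following two classes.
\begin{itemize}
\item We write $v\in\fC_\nu(A)$ if $[v]\cru A/T$ and $v=v_1+v_2$, with
\[
[v_1]_\nu\shp A/T,\qquad\|v_2\|_\loc\cru AT^{-c^6}.
\]
\item We write $w\in\fW(A)$ if $\|w\|\shp A$ and $w=w_1+w_2$, with $w_1$ supported in $|x|\lesssim T^4$ and
\[
[w_1]\cru A/T,\qquad\|w_2\|\cru AT^{-c^6}.
\]
\end{itemize}
The first class is used for coefficients, and the second for the wave of one source. Both are preserved by smooth dyadic multipliers at frequencies $\gtrsim T^{-3}$. The gain $T^{-c^6}$ absorbs any crude loss.

\begin{prop}\label{prop:sharp}
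For all $\la,\nu\gtrsim T^{-3}$,
\[
U_\la\in\fW(\la^{1/4}\jb\la^{-*}),\qquad W_\la\in\fC_\nu(\la^{1/4}\jb\la^{-*}),\qquad W_\la\in\fC_\la(\la^{1/2}\jb\la^{-*}).
\]
\end{prop}

\begin{proof}
We shall sum $L^2$-small pieces of the $U_n$ on a ball of radius $T^4$ in the following way. The sources within distance $T^5$ have total amplitude at most $T^{5\delta}$. The other sources together gain a factor $T^{-1+5\delta}$, by Lemma~\ref{lem:decay}.

Suppose that $t^{-c^2}\le\la\le t^{c^2}$. A ball of radius $d$ meets the shell containing a core within a solid angle $O(d^2/t^2)$. Hence
\[
\|U_\la^\circ\|_{L^2(B(x,d))}\shp\frac d{t+d+|x|}\,\la^{1/2}\jb\la^{-*}.
\]
Summing over the sources, we get $W_\la\in\fC_\nu(\la^{1/2}\jb\la^{-*})$ for every $\nu$. The claim for $U_\la$ follows directly from Lemma~\ref{lem:core}.

If $\la>t^{c^2}$, all three claims follow from the crude bounds, with $v_1=w_1=0$. If $\la<t^{-c^2}$, the same is true of the first two, thanks to the spare factor $\la^{1/4}$. It remains to prove the third claim for $T^{-3}\lesssim\la<t^{-c^2}$.

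Put
\[
s_1=\max(T_0,t^c),\qquad s_2=\min\big(t,\max(s_1,t^{c^5}/\la)\big).
\]
We split Duhamel's formula for $f_\la(t)$ into four parts. Estimates at a time $s$ are used with $s$ in place of $T$.

\emph{The value at $s_1$.} As in Lemma~\ref{lem:core}, $\|f(s_1)\|_\la\shp\la^{1/2}$. By Lemma~\ref{lem:decay}, the sum of these terms over the sources can be put into $v_1$.

\emph{The interval $[s_2,t]$.} Here $s\la\ge t^{c^5}$. For blocks with $\la_2\gg\la$, we use Lemmas~\ref{lem:null}, \ref{lem:bil} and \ref{lem:res} with $j=1$, together with \eqref{eq:nf}. On each dyadic interval this bounds their integral in $L^2$ by $\cru\la^{1/2}(s\la)^{-1/2}$. The other blocks contribute $\cru\la^{3/2}$ by \eqref{eq:Atriv}, and $\cC U$ contributes $\cru\la^{1/2}s^{-1/2}$ by \eqref{eq:Ccrude}. Thus
\[
\|f_\la(t)-f_\la(s_2)\|\cru\la^{1/2}t^{-c^5/2},
\]
while $\|f(t)-f(s_2)\|_\la\cru\la^{1/2}$. The sum of these terms over the sources is $v_2$.

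\emph{The interval $[s_1,s_2]$: the term $\cC U$ and the blocks with $\la_2\lesssim\la$.} Here $s\la\le t^{c^5}$, so the weight $\jb{\la x}$ costs at most $t^{c^5}$. By \eqref{eq:Atriv} and \eqref{eq:Ccrude}, the contribution to $\|f\|_\la$ is
\[
\cru t^{c^5}\la^{1/2}(\la+s_1^{-1/2})\lesssim t^{-c^3}\la^{1/2}.
\]
These terms also go into $v_1$.

\emph{The interval $[s_1,s_2]$: the blocks with $\la_2\gg\la$.} We first sum over the sources, which replaces $U$ by $W$. Since $\la_1\sim\la_2$, the bound \eqref{eq:kernel} shows that the result at $(t,x)$ is at most a constant times
\begin{equation}\label{eq:kirch}
\int_{s_1}^{s_2}\int_{\R^3}\frac{\la^3}{\jb{\la(t-s)}\jb{\la(|x-y|-t+s)}^{10}}\sum_{\mu\ge\la}|W_\mu(s,y)|^2\,dy\,ds .
\end{equation}
We claim that this is $\shp\la/t$. The norm $[\cdot]_\la$ of this part is then $\shp\la^{1/2}/t$, and the proof is complete.

The region $|y-x|\ge T^4$ is negligible by \eqref{eq:Wball}. In the remaining ball, subtract from $W_\mu(s)$ the cores, at time $s$, of the sources within distance $T^5$, for each $s^{-c^3}\le\mu\le s^{c^3}$. What is left has total squared norm $\cru s^{-c^3}\le t^{-c^4}$. Since
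\[
\int_{s_1}^{s_2}\la^3\jb{\la(t-s)}^{-1}ds\lesssim\la\,t^{-1+c^5}\log t,
\]
its contribution is acceptable.

For the cores, Cauchy--Schwarz in $n$ reduces the claim to a single source, at the cost of $T^{C\delta}$. Its core has thickness at most $s^{3c^3}\le1/\la$, so we may replace $y$ by $s\hat y$ in the kernel. We then apply Lemma~\ref{lem:core} and rescale to $\la=1$. It remains to show that, for all $t>0$,
\[
\int_0^t\jb{t-s}^{-1}\int_{\mathbb S^2}\jb{|x-s\om|-t+s}^{-10}\,d\om\,ds\lesssim\frac{\log(2+t)}t .
\]
This is clear if $t\le10$, if $r=|x|\le1$, and for the range $s\le1$. Otherwise, put $u=|x-s\om|$, so that $d\om=2\pi u\,du/(rs)$. The integrand in $s$ is then
\[
\lesssim(rs)^{-1}\jb{(|2s-t|-r)_+}^{-2}.
\]
Its integral over $[1,t]$ is $O(t^{-1}\log t)$ if $r\ge t/2$, and $O(t^{-1})$ if $r\le t/2$.
\end{proof}

\subsection{Sharp products}

We say that $v$ \emph{acts with size $A$} if multiplication by $v$ maps $\fW(A')$ into $\fW(AA')$, and $\fC_\nu(A')$ into $\fC_\nu(AA')$ for all $\nu\gtrsim T^{-3}$.

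\begin{lemma}\label{lem:rules}
\begin{enumerate}
\item[(a)] Let $\la_*\gtrsim T^{-3}$, and let $m$ be $\theta$-adapted, with $\theta=1$ or $\theta\gtrsim(T\la_*)^{-1/2}$. If $v\in\fC_{\la_*}(A)$ and $w\in\fW(A')$, then
\[
\|B_m(v,w)\|\shp\la_*^{1/2}AA'/T .
\]
If $\theta=1$, then moreover $B_m(v,w)\in\fW(\la_*^{1/2}AA'/T)$.
\item[(b)] Each function on the left of \eqref{eq:trunc} acts with the size given on the right.
\item[(c)] For $T^{-3}\lesssim\nu\lesssim\la$, we have $\cN_\la,\cY_\la\in\fC_\nu(T^{-1}\la^{1/2}\jb\la^{-*})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write
\[
B_m(v,w)=B_m(v_1,w)+B_m(v_2,w_1)+B_m(v_2,w_2),
\]
and apply Lemma~\ref{lem:bil}, placing $w$, $v_2$ and $w_2$ in $L^2$, respectively. In the middle term we may restrict $v_2$ to $|x|\lesssim T^4$, since the kernel decays rapidly beyond $T^3$. For $\theta=1$, the required splitting is $B_m(v,w_1)+B_m(v,w_2)$, up to a negligible tail.

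(b) and (c). The same splitting, with \eqref{eq:prod1} and \eqref{eq:prod2}, gives two rules.
\begin{itemize}
\item If $v_\la\in\fC_\la(A)$, then $v_\la$ acts with size $\la^{1/2}A/T$.
\item If $v\in\fC_\la(1)$, $w\in\fC_\nu(1)$ and $\nu\lesssim\la$, then $P_\la(vw)\in\fC_\nu(\la^{1/2}/T)$.
\end{itemize}
The first rule and Proposition~\ref{prop:sharp} prove (b) for $h$ and its derivatives, because frequencies below $T^{-3}$ gain a power of $T$ in \eqref{eq:Wcrude}. The proposition also shows that $\cD h$ and its derivatives lie in every $\fC_\nu(1)$. This proves (c) for the first two terms in \eqref{eq:terms}, and the others gain $T^{-1/2}$. In the same way, $V_\la$ and $(1-\Pi)W_\la$ lie in $\fC_\la(T^{-1}\la^{-1/2}\jb\la^{-*})$, which gives the rest of (b).
\end{proof}

\section{The weighted estimate}\label{sec:weight}

\begin{prop}\label{prop:weight}
Under the assumption \eqref{eq:boot}, $\|f(t)\|_{X^{10}}\lesssim t^{C\delta}$ on $[T_0,T_*]$.
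\end{prop}

\begin{proof}
It suffices to bound $\|f_\la\|+\la\|P_\la(xf)\|$. If $\la\ge T^c$, this quantity is $\lesssim\la^{-10}$ on $J$ by \eqref{eq:fcrude}. We shall show that for $\la\le T^c$ its increase over $J$ is $\shp\la^{1/2-\delta}\jb\la^{-10}$. Summation over dyadic intervals then proves the proposition.

\emph{Step 1: the unweighted bound.} Blocks with $\la_*<T^{-3}$ gain a factor $(T\la_*)^{3/4}\le T^{-3/2}$ from \eqref{eq:Wcrude}. This is enough for all the source terms below, so we leave these blocks aside. To every other block we attach the number
\[
\beta=\begin{cases}\la_1\la_2^{1/4}\jb{\la_2}^{-*}&\text{if }\la_1\le\la_0\quad(\text{so }\la_2\sim\la_0),\\[2pt]\la_0^{1/2}\la_2^{1/4}\jb{\la_2}^{-*}&\text{if }\la_1>\la_0\quad(\text{so }\la_2\sim\la_1).\end{cases}
\]
Then
\begin{equation}\label{eq:beta}
\sum_{\la_1,\la_2}\frac{\la_2}{\la_1}\beta\shp\la_0^{1/2}\jb{\la_0}^{-*},\qquad\frac{\la_0}{\la_*}\lesssim\frac{\la_2}{\la_1}.
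\end{equation}
By Proposition~\ref{prop:sharp} and Lemma~\ref{lem:rules}(a), $B_m(W_{\la_1},U_{\la_2})\in\fW(\beta/T)$ for regular $m$. Together with \eqref{eq:Ccrude}, this gives
\begin{equation}\label{eq:dtf}
\|\partial_tf_\la\|\shp T^{-1}\la^{1/2-\delta}\jb\la^{-*},
\end{equation}
and it gives $\sL U_\mu\in\fW(T^{-1}\mu^{1/4}\jb\mu^{-*})$ for $\mu\gtrsim1/T$. Using also Lemma~\ref{lem:rules}(c), we conclude that for $\la_0\gtrsim1/T$ and for any symbol as in Lemma~\ref{lem:rules}(a),
\begin{equation}\label{eq:four}
\begin{aligned}
&\|B_m(W_{\la_1},U_{\la_2})\|+T\la_1\|B_m((1-\Pi)W_{\la_1},U_{\la_2})\|\\
&\qquad+T\|B_m(\sL W_{\la_1},U_{\la_2})\|+T\|B_m(W_{\la_1},\sL U_{\la_2})\|\shp\beta/T .
\end{aligned}
\end{equation}

\emph{Step 2: the cubic terms.} We claim that
\begin{equation}\label{eq:Csharp}
\|e^{-it|D|}\cC U\|_\la\shp T^{-1}\la^{1/2-\delta}\jb\la^{-*}.
\end{equation}
For $\la\notin[T^{-c},T^c]$, this follows from \eqref{eq:Ccrude}. For the other $\la$, it suffices to show that $\|\jb{x/T}P_\la\cC U\|\shp T^{-2}\jb\la^{-*}$.

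We repeat the proof of Lemma~\ref{lem:cubic}. Terms in which the input or the intermediate frequency is below $T^{-2c}$ are negligible by \eqref{eq:step}. In the other terms, $x/T$ commutes with the multipliers up to $O(T^{-1+2c})$, and
\[
\frac xTU_\mu=-\frac tT\hat DU_\mu+\frac1Te^{it|D|}(xf_\mu)\in\fW(\mu^{1/4}\jb\mu^{-*}).
\]
Each coefficient is a bounded function times a product of the functions in \eqref{eq:trunc}. By Lemma~\ref{lem:rules}(b), it acts with the size $A$ listed in the proof of Lemma~\ref{lem:cubic}. This proves \eqref{eq:Csharp}.

\emph{Step 3: the normal form.} Put $Y=e^{it|D|}(xf)$. We differentiate the Fourier transform of \eqref{eq:U} in $\xi_0$, with $\xi_1$ fixed. Since $\nabla_{\xi_0}\Phi=\om_2-\om_0$, we get
\[
\sL Y=\cA Y+\cA'U-t\cA''U+(x+t\hat D)\cC U .
\]
In $\cA'$ the derivative falls on the symbol, and the blocks are $\la_0^{-1}$ times blocks with regular symbols. In $\cA''$ the symbol of each block is multiplied by $\om_2-\om_0$.

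By \eqref{eq:beta} and \eqref{eq:Csharp}, the following terms have norm $\shp T^{-1}\la_0^{-1/2-\delta}\jb{\la_0}^{-*}$ at frequency $\la_0$: the term $\cA'U$, the cubic term, and, if $\la_0\lesssim1/T$, the term $t\cA''U$.

For $\la_0\gg1/T$, we use \eqref{eq:angles} to write the symbol of a block of $\cA''$ as
\[
\frac{\la_2}{\la_1}m\,(\om_2-\om_0)=-\frac{\la_2k_1}{\la_1k_2}\,m\,(\om_1-\om_0)-\frac\Phi{\la_1}\,\frac{\la_2}{k_2}\,m\,\om_0 .
\]
In the first term, split $m$ as in Lemma~\ref{lem:null}. The part containing $m_1$ vanishes to second order on the diagonal. We apply Lemma~\ref{lem:res} to it with $j=2$ if $T\la_*\ge1$, and otherwise leave it as it is. The whole symbol then takes the form
\[
(T\la_*)^{-1}m'+i\Phi\,\la_*^{-1}m''+m'''(1-\Pi(\om_1)),
\]
where $m',m'',m'''$ are sums of logarithmically many symbols allowed in \eqref{eq:four}.

Define
\[
M=\sum t\,\la_*^{-1}B_{m''}(W_{\la_1},U_{\la_2}),\qquad Z=Y+M,
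\]
where the sum is over these blocks. By \eqref{eq:nf}, \eqref{eq:beta} and \eqref{eq:four},
\begin{equation}\label{eq:Z}
\sL Z=\cA Y+E,\qquad\|M_\la\|+T\|E_\la\|\shp\la^{-1/2-\delta}\jb\la^{-*}.
\end{equation}
By \eqref{eq:Atriv}, $\|P_\la\cA Y\|\cru T^{-1}\jb\la^{-*}$. For $\la\le T^{-c}$ this is $\lesssim T^{-1}\la^{-1/2}$, and the required bound follows from \eqref{eq:dtf} and \eqref{eq:Z}.

\emph{Step 4: the correction does not concentrate.} We claim that
\begin{equation}\label{eq:M}
M_\mu\in\fW(\mu^{-1/2}\jb\mu^{-*})\qquad\text{for }\mu\gtrsim T^{-c}.
\end{equation}
It is enough to show that $B_m(W_{\la_1},U_{\la_2})\in\fW(\beta/T)$ when $\la_2\gtrsim T^{-c}$ and $m$ is $\theta$-adapted with $(T\la_*)^{-1/2}\lesssim\theta<1$. The $L^2$ bound is part of \eqref{eq:four}.

Split $f_{\la_2}$ with the cutoff $\chi(x/(T\theta))$. The outer part has norm
\[
\lesssim(T\theta\la_2)^{-1}\|f\|_{\la_2}\lesssim T^{-1/4}\|f\|_{\la_2},
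\]
so by Lemma~\ref{lem:bil} it contributes to $w_2$.

For the inner part, use $B_m=\sum_\om B_\om$. Each term has Morrey norm $\cru\beta/T^2$, by Lemmas~\ref{lem:decay} and \ref{lem:bil}. Since $1/(\la_*\theta)\lesssim T\theta$, nonstationary phase shows that this term is negligible outside the two balls $B(\pm t\om,R)$, where $R=T^{1+\eta}\theta$. A ball of radius $d$ meets $\cru1+d^2/R^2$ of these balls, and they overlap $\cru1$ times. Hence the sum also has Morrey norm $\cru\beta/T^2$. This proves \eqref{eq:M}.

\emph{Step 5: the frequencies $T^{-c}\le\la\le T^c$.} We write \eqref{eq:Z} as
\[
\sL Z=\cA Z-\cA M+E .
\]
By \eqref{eq:M}, for $\mu\gtrsim\la$ the function $\la^{3/4}M_\mu$ lies in the same class as $U_\mu$. Step 1 therefore gives $\|P_\la\cA M\|\shp T^{-1}\la^{-1/4}\jb\la^{-*}$.

By \eqref{eq:fcrude} and \eqref{eq:Z}, Lemma~\ref{lem:cons} applies to $Z$ with $a(D)=P_\la^2$. The energy identity for $Z_\la$ now yields, for $t_1<t_2$ in $J$,
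\[
\|Z_\la(t_2)\|-\|Z_\la(t_1)\|\lesssim T^{-1/10}+\int_J\|P_\la(E-\cA M)\|\,dt\shp\la^{-1/2-\delta}\jb\la^{-10}.
\]
Since $\|P_\la(xf)\|=\|Z_\la-M_\la\|$, the proof is complete.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:out}]
Since $\delta=c\eta$, Proposition~\ref{prop:weight} improves \eqref{eq:boot} by a factor $\frac12$ if $c$ is small and $T_1$ is large. The bound \eqref{eq:Wball} and the weighted $H^N$ bounds in the proof of Proposition~\ref{prop:high} control \eqref{eq:locnorm} on bounded time intervals. Also $\|h\|_{L^\infty}\cru T^{-1}$. By Proposition~\ref{prop:local} and a continuity argument, the solution is global and \eqref{eq:boot} holds for all time. The decay of the metric follows from \eqref{eq:Wcrude}, with \eqref{eq:red} and \eqref{eq:Ncrude} for the time derivatives. Since $h$ is uniformly small, the level sets of $t$ are Cauchy hypersurfaces.

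We turn to completeness. Consider a future inextendible causal geodesic with tangent $p$, normalized by $g(p,p)\in\{0,-1\}$. It reaches all times $t$. Put $E=-p_0\sim p^0$. The geodesic equation gives
\[
\frac{dE}{dt}=-\frac{\partial_th_{\alpha\beta}\,p^\alpha p^\beta}{2p^0}.
\]
As long as $E\ge t^{1/2}$, the velocity is $dx/dt=-\om+O(\epsilon)$ for a unit vector $\om$ with $|d\om/dt|\lesssim\epsilon$. Here $\epsilon=T^{-1+C_0\eta}$ as before. Therefore
\[
\tfrac d{dt}\log E=b(t,x,\om)+O(\epsilon^2),\qquad b=-\tfrac12\pi^{\alpha\beta}l_\alpha(\om)l_\beta(\om).
\]
Lemma~\ref{lem:avg} applies to $b$, and it gives $\frac d{dt}(\log E-q)=O(T^{-1-\eta})$ along the geodesic. So $\log E$ changes by $O(T^{-\eta})$ on any subinterval of $[T,2T]$ on which $E\ge t^{1/2}$. These errors are summable over dyadic $T$, and hence $E=O(t^{1/2})$. The affine length $\int dt/p^0$ is thus infinite.

Finally, let $S(t)=\widehat f(t)\otimes\overline{\widehat f(t)}$. By \eqref{eq:fcrude}, the part of $S$ outside $T^{-c}\le|\xi|\le T^c$ has $L^1$ norm $\cru T^{-c}$. The remaining part, cut off smoothly, has a gradient of $L^1$ norm $\cru1$. Mollifying it at the scale $T^{-2c}$ therefore changes it by $\cru T^{-2c}$ in $L^1$. By duality and \eqref{eq:cons}, the mollified function varies by $O(T^{-1/5}\log T)$ in $L^1$ over $J$. Hence $S$ varies by $O(T^{-c/2})$ over $J$, and \eqref{eq:spectrum} follows.
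\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We place the data at time $T_0=T_1$, with unit lapse and zero shift. Set $\pi_{jk}=-2K_{jk}$, and determine $\pi_{0\beta}$ from $\Gamma(h,\cD h)=0$. Let $N_0=N+4$. By \eqref{eq:sparse}, $A_1\lesssim1$, so $A_2^2\le A_1A_3\lesssim A_3$. Hence $|\nabla^j\cD h|\lesssim\varepsilon A_3$ for $1\le j\le N+3$. The averages of $A_1$ over large balls tend to zero uniformly, so $h=\sum h_\la$.

We express $W_\la$ as a convolution of $\nabla\cD h$ if $\la\le1$, and of $\nabla^{N+3}\cD h$ if $\la>1$. This gives $|W_\la|\lesssim\varepsilon\sum_na_nw_\la(\cdot-p_n)$, where
\[
w_\la(x)=\begin{cases}\la^2\log(2+1/\la)\jb{\la x}^{-3},&\la\le1,\\ \la^{-N-3}\jb x^{-3},&\la>1.\end{cases}
\]
Let $\widetilde P_\la$ be a dyadic multiplier with $\widetilde P_\la P_\la=P_\la$, and define
\[
U_n(T_0)=\sum_\la\widetilde P_\la\Big(\frac{a_nw_\la(\cdot-p_n)}{\sum_ja_jw_\la(\cdot-p_j)}\,W_\la\Big).
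\]
These functions add up to $W$. The norm $\|\jb{\la x}w_\la\|$ is $\lesssim\la^{1/2}\log(2+1/\la)$ for $\la\le1$, and $\lesssim\la^{-N-2}$ for $\la>1$. Applying $e^{-iT_0|D|}$ costs a factor $\jb{T_0\la}$. Thus $\|f_n\|_{X^{N+1}}\le(\varepsilon/\varepsilon_0)a_n$ if $\varepsilon_0$ is small in terms of $T_1$.

Now apply Theorem~\ref{thm:out} with the amplitudes $(\varepsilon/\varepsilon_0)a_n$. The bound \eqref{eq:Wball} is linear in the amplitudes, so the decay estimate carries the factor $\varepsilon$. The past is treated by replacing $K$ with $-K$. A causally complete development has no proper extension, so this is the maximal one; see \cite{CBG}, and \cite{Chr} for uniqueness at finite Sobolev regularity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ACP}]
Take $a_n=1/C_*$. Outside the balls, the $j$th derivative of $m_n/|x-p_n|$ is $O(\varepsilon\jb{x-p_n}^{-1-j})$, and products are controlled by $A_1\lesssim1$ and $A_2^2\lesssim A_3$. Inside the balls, $A_3\gtrsim1/C_*$. Hence \eqref{eq:data} holds with $\varepsilon$ replaced by $C(C_*)\varepsilon$.
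\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dec}]
Let $R=\inf_{n\ne1}|p_n|$. On compact sets, the terms of $A_j$ with $n\ne1$ add up to $O(R^{\delta-1})$. This proves the first claim.

On bounded time intervals, the solutions are uniformly bounded in the norm \eqref{eq:locnorm}. By compactness and the uniqueness in Proposition~\ref{prop:local}, they converge locally to the solution $W^\infty$ with the limiting data. Here we use that the kernel in \eqref{eq:V} is integrable. By Lemma~\ref{lem:decay}, $\sum_{n\ne1}U_n(t)\to0$ in $L^2_\loc$. Bounded subsets of $X^{10}$ are precompact in $L^2$, so $U_1(t)\to W^\infty(t)$ in $L^2$ for each $t$. Since \eqref{eq:spectrum} is uniform along the sequence, the spectra converge in $L^1$.
\end{proof}

\appendix

\section{On the proof of Proposition~\ref{prop:local}}\label{sec:local}

In this appendix, constants may depend on the compact time interval and on the bound for \eqref{eq:locnorm}.

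\subsection{The nonlinear system}

The data have finite norm \eqref{eq:locnorm} by Lemma~\ref{lem:decay} and \eqref{eq:sparse}, and $\|h\|_{L^\infty}$ is small. The multiplier in \eqref{eq:V} and its gradient are bounded on $L^2$, and their kernels decay rapidly at infinity. They are therefore bounded in each of the local norms in \eqref{eq:locnorm}.

Since $\partial_tV$ cancels, \eqref{eq:red} is a symmetrizable hyperbolic system for $(h,\nabla h,\pi)$, in which $V$ and $\nabla V$ are tame terms of order zero. The usual iteration, with energy estimates on truncated cones over the balls $B(x,d)$, gives existence, uniqueness and continuation, as in the uniformly local theory of \cite{Kato}.

We may now regard $g^{00}V$ as a given gauge source. Put $\Xi=\Gamma(h,\partial h)-g^{00}V$. By \eqref{eq:ricci}, $2\,\mathrm{Ric}_{\alpha\beta}=\partial_\alpha\Xi_\beta+\partial_\beta\Xi_\alpha$. Initially $\Xi=0$. The second fundamental form does not involve $\partial_tg_{0\beta}$, so the constraints hold initially, and they give $\partial_t\Xi=0$. By the Bianchi identity, $\Xi$ solves a homogeneous linear wave equation. Hence $\Xi=0$ and $\mathrm{Ric}=0$.

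\subsection{The linear equation}

Let $\la\le1$ and $d\ge1/\la$. We estimate the products in \eqref{eq:terms} in $L^1(B(x,d))$ and use Bernstein's inequality. This gives
\[
\|\cN_\la\|_{L^2(B(x,d))}\lesssim\la^{3/2}(d^{1/2}+\la d),
\]
and so $[\cN_\la]\lesssim\la^2$. Initially $[W_\la]\lesssim\la^{5/4}$, and by Duhamel's formula this bound persists.

It follows that \eqref{eq:trunc}, \eqref{eq:Atriv} and Lemma~\ref{lem:cubic} hold with time-dependent constants, without the assumption \eqref{eq:boot}. The blocks with $\la_0\ll\la_2$ also gain $\la_0^{1/2}$, by \eqref{eq:prod1}. Thus, apart from its first-order part, $\cA+\cC$ is bounded for the norm
\begin{equation}\label{eq:linnorm}
\sup_{\la\le1}\la^{\delta-1/2}\|\jb{\la(x-p)}U_\la\|+\|\jb{x-p}P_{\ge1}U\|_{H^N},
\end{equation}
uniformly in $p$. It is also bounded for the norm $\|\jb x^{-1}U\|_{H^1}$. Indeed, $\jb x^{-2}$ is a Muckenhoupt $A_2$ weight, so the multipliers of order zero are bounded. The sums over low input frequencies converge because $\|W_{\le\mu}\|_{L^\infty}\lesssim\mu^{7/4}$.

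The first-order part is symmetrized as in the proof of Proposition~\ref{prop:high}, and no averaging is needed on a compact time interval. The commutator $[x,|D|]$ has order zero. Energy estimates and Friedrichs regularization therefore show that \eqref{eq:U} is well posed in both norms.

By Lemma~\ref{lem:decay}, the series $\sum_nU_n(T_0)$ converges absolutely to $W(T_0)$ in the second norm. Since $W$ solves \eqref{eq:U}, uniqueness gives $W=\sum_nU_n$. Finally, $a_n^{-1}U_n$ is bounded in \eqref{eq:linnorm} with $p=p_n$, uniformly in $n$. By the equation, its profile is then uniformly Lipschitz in time with values in $X^{10}$. \qed

\end{document}
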